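# The Euler characteristic of an elliptic affine Springer fiber

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sage computed the Euler characteristics of the homogeneous affine Springer fibers of Coxeter slope for $SL_n$ and $Sp_{2n}$. We prove a closed formula for every nil-elliptic element of every complex semisimple group, and every parahoric subgroup contained in $G(\mathbb C[[t]])$. It is a sum of nonnegative terms, indexed by the reduced reflection factorizations of the monodromy and polynomial in the root valuations.

## 1. Introduction

Let $G$ be a simply connected semisimple group of rank $r$ over $\mathbb C$, with maximal torus $T$, Weyl group $W$ and coroot lattice $Q^\vee$. Put $O=\mathbb C[[t]]$ and $F=\mathbb C((t))$.

A set $I$ of simple reflections defines a parabolic subalgebra $\mathfrak l_I\oplus\mathfrak n_I$ and a parahoric subgroup $\mathbf P_I\subset G(O)$ with Lie algebra $\mathfrak p_I$. Put $\mathfrak p_I^+=\mathfrak n_I+t\mathfrak g(O)$. Let $\gamma\in\mathfrak g(F)$ be *nil-elliptic*, that is, regular semisimple, topologically nilpotent and elliptic. Then
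$$\mathrm{Fl}_{I,\gamma}=\{g\mathbf P_I:\mathrm{Ad}(g^{-1})\gamma\in\mathfrak p_I\},\qquad \mathrm{Fl}^+_{I,\gamma}=\{g\mathbf P_I:\mathrm{Ad}(g^{-1})\gamma\in\mathfrak p_I^+\}$$
are projective varieties [KL]. We write $\mathrm{Fl}_\gamma$ for $\mathrm{Fl}_{\emptyset,\gamma}$, and $\mathrm{Gr}_\gamma$ when $\mathbf P_I=G(O)$.

Over $\bar F$, the element $\gamma$ is conjugate to a Puiseux series $\gamma(t)=\sum_{\lambda>0}X_\lambda t^\lambda$ with $X_\lambda\in\mathfrak t$. It satisfies $\gamma(e^{2\pi i}t)=w\gamma(t)$ for some $w\in W$ with $\mathfrak t^w=0$. The *root valuations* are $\nu_\alpha=\operatorname{val}\alpha(\gamma(t))$. We use the following notation.

- $\mathrm{Red}(w)$ is the set of tuples $\underline\alpha=(\alpha_1,\dots,\alpha_r)$ of positive roots with $s_{\alpha_1}\cdots s_{\alpha_r}=w$.
- $\operatorname{ind}(\underline\alpha)=[Q^\vee:\sum_i\mathbb Z\alpha_i^\vee]$.
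- If $v\in W$ has eigenvalues $e^{2\pi i\theta_j}$ with $0\le\theta_j<1$, then $\Theta(v)$ is the product of the nonzero $\theta_j$.
- $\pi_I(v)$ is the number of fixed points of $v$ on $W/W_I$.

**Theorem.** *For every nil-elliptic $\gamma$ and every $I$,*
$$\chi(\mathrm{Fl}_{I,\gamma})=\frac1{r!}\sum_{\underline\alpha\in\mathrm{Red}(w)}\operatorname{ind}(\underline\alpha)\sum_{k=0}^r\binom rk\,\nu_{\alpha_1}\cdots\nu_{\alpha_k}\,(\Theta\pi_I)(s_{\alpha_{k+1}}\cdots s_{\alpha_r}).$$
*The same formula with an extra factor $(-1)^{r-k}$ gives $\chi(\mathrm{Fl}^+_{I,\gamma})$. In particular,*
$$\chi(\mathrm{Fl}_\gamma)=\frac{|W|}{r!}\sum_{\underline\alpha\in\mathrm{Red}(w)}\operatorname{ind}(\underline\alpha)\,\nu_{\alpha_1}\cdots\nu_{\alpha_r}.$$

**Corollary 1.** *Suppose all root valuations equal $\nu$. Put $n(w)=\frac1{r!}\sum_{\underline\alpha}\operatorname{ind}(\underline\alpha)$, and let $\theta_1,\dots,\theta_r$ be the numbers attached to $w$. Then*
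$$\chi(\mathrm{Fl}_\gamma)=n(w)\,|W|\,\nu^r,\qquad \chi(\mathrm{Gr}_\gamma)=n(w)\prod_{j=1}^r(\nu+\theta_j).$$

Sage [Sa, Prop. 4.5] classified the homogeneous nil-elliptic classes in $\mathfrak{sp}_{2n}(F)$. Their characteristic polynomials are $\prod_{i=1}^p(\mu^{2d}-b_it^s)$, where $n=pd$, $s>0$, $\gcd(s,2d)=1$, and the $b_i\in\mathbb C^*$ are distinct. He computed the Euler characteristics for $p=1$.

**Corollary 2.** *For these classes and all $p$, put $a_p(d)=\sum_{0\le k\le p/2}\frac{p!\,d^k}{k!\,(p-2k)!}$. Then*
$$\chi(\mathrm{Fl}_\gamma)=s^n\frac{n!}{(d!)^p}\,a_p(d),\qquad\chi(\mathrm{Gr}_\gamma)=\binom{d+(s-1)/2}{d}^{p}a_p(d).$$

### Previous results and what is new

For homogeneous elements of Coxeter slope, the Euler characteristics were found by Lusztig–Smelt [LS], Fan [Fa], Sage [Sa] and Sommers [So]. Together these papers cover all types and all parahorics. In type A, after work of Beauville [Be], Fantechi–Göttsche–van Straten [FGS] and Piontkowski [P], Kivinen and Tsai [KT] determined even the weight polynomials for all tamely ramified elements. Their method is specific to $GL_n$.

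In other types the fibers need not have affine pavings (Bernstein–Kazhdan, appendix to [KL]). The following results are known.

- Equivalued fibers are paved by affine bundles over Hessenberg varieties [GKM].
- An inductive algorithm reduces general fibers to a finite list of auxiliary varieties [Ts].
- Homogeneous fibers give Cherednik algebra modules, worked out explicitly in rank two [OY].
- Certain minimal elliptic fibers in type C have affine pavings [BH].

Character formulas in the homogeneous case are conjectured in [Tr, TX]. Goresky, Kottwitz and MacPherson conjecture that the cohomology depends only on $(w,(\nu_\alpha))$. A proof for $GL_n$ is announced in [Ch]; see [JKLT] for a recent account.

To my knowledge, no general formula was known outside type A, even for homogeneous elements. The Theorem gives one with no homogeneity assumption. It also proves the Goresky–Kottwitz–MacPherson conjecture at the level of Euler characteristics, for elliptic elements in all types. In type A it is a different formula for numbers determined in [KT]. Unlike [Sa], we do not treat positive characteristic, or parahorics contained in no hyperspecial subgroup.

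### Method

We embed the fiber in a Hitchin fibration and deform it. Only those nearby fibers whose cameral cover has the least possible branching contribute. This step follows the ideas of [Be, FGS, MS]. We count these fibers on a Hurwitz space of the kind used in Lyashko–Looijenga theory (see [DLM]). The count is the local degree of a map that is not quasi-homogeneous, and we evaluate it as a generalized Lelong number [De].

## 2. Minimal covers

In this section $w\in W$ is arbitrary. Fix a $W$-invariant Hermitian norm on $\mathfrak t$, and write $\langle\,,\rangle$ for the Killing form. Put $\ell(v)=\operatorname{codim}\mathfrak t^v$. By [Ca], this is the least number of reflections with product $v$. In a shortest factorization the roots are linearly independent, and their kernels intersect in $\mathfrak t^v$.

A *cover* is a smooth, possibly disconnected, branched $W$-cover of $\mathbb C$ with finitely many branch points. A *framing* is a choice of sheet over the large positive reals. A *marking* is a point $o$ over $0$.

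A *section* over an open set is a $W$-equivariant holomorphic map $f$ from its preimage to $\mathfrak t$. The function $\log|f|$ is single-valued and subharmonic. A framed cover has *type* $w$ if sections near $\infty$ satisfy $f(e^{2\pi i}t)=wf(t)$ on the framing sheet.

The local monodromies $w_v$ satisfy $\sum_v\ell(w_v)\ge\ell(w)$. We call the cover *minimal* if equality holds. By subadditivity of $\ell$, if a minimal cover is restricted to a disc and extended without branching outside it, the result is minimal.

Fix a minimal framed marked cover of type $w$. Let $\xi_1,\dots,\xi_r$ be a basis of $\mathfrak t$ with $w\xi_j=e^{2\pi i\theta_j}\xi_j$ and $0\le\theta_j<1$. A *monomial* is an expression $Xt^\lambda$ with $\lambda\ge0$ and $wX=e^{2\pi i\lambda}X$. It is a section near $\infty$. Let $R(Xt^\lambda)$ be the infimum of those $R$ for which it continues to a section over $|t|>R$.

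**Lemma 2.1.** *There is a unique section $[Xt^\lambda]$ over $\mathbb C$ whose difference from $Xt^\lambda$ tends to $0$ at $\infty$. The sections $e_j=[\xi_jt^{\theta_j}]$ form a basis of the sheaf of sections over $\mathbb C$.*

*Proof.* Extend this sheaf to a vector bundle $\mathcal E$ on $\mathbb P^1$ by taking the $\xi_jt^{\theta_j}$ as a basis at $\infty$. The determinant of a local basis vanishes to order $\ell(w_v)/2$ at $v$, and has a pole of order $\ell(w)/2$ at $\infty$. Thus $\deg\mathcal E=0$. The maximum principle gives $H^0(\mathcal E(-\infty))=0$. Hence $\mathcal E$ is trivial and $H^1(\mathcal E(-\infty))=0$. Both assertions follow. ∎

Suppose all branch points lie in $|t|\le R$, and write $[Xt^\lambda]=Xt^\lambda+\sum_{\mu<0}Y_\mu t^\mu$. The mean of $|[Xt^\lambda]|^2$ over a circle increases with the radius. Differentiating gives $\sum|\mu||Y_\mu|^2R^{2\mu}\le\lambda|X|^2R^{2\lambda}$, and therefore
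$$\bigl|[Xt^\lambda]-Xt^\lambda\bigr|\le C_\lambda|X|R^\lambda(R/|t|)^{1/|W|}\qquad(|t|\ge2R).\tag{1}$$

Let $E$ be the matrix with columns $e_j$. For a section $f$ near the circle $|t|=R$, the function $E^{-1}f$ is single-valued. Put
$$\mathcal C_R(f)=\frac1{2\pi i}\oint_{|t|=R}E(o)E(t)^{-1}f(t)\,\frac{dt}t .$$
This equals $f(o)$ if $f$ extends to the disc. It vanishes if $f$ extends to the exterior and tends to $0$ at $\infty$. Hence
$$[Xt^\lambda](o)=\mathcal C_R(Xt^\lambda)\quad\text{for }R>R(Xt^\lambda).\tag{2}$$

**Lemma 2.2.** *If no branch point has modulus in $(R/2,3R/2)$, then $|\mathcal C_R(f)|\le C\max_{|t|=R}|f|$, where $C$ depends only on $W$.*

*Proof.* Rescale so that $R=1$. It suffices to prove $|\phi(o)|\le C|\phi(t_0)|$ when $|t_0|=1$ and $\phi=Ex$ with $x$ constant.

Let $m(s)=\max_{|t-t_0|\le s}|\phi|$ and $\theta=1-1/|W|$. The function $\log m$ is convex in $\log s$, and $m(s)=O(s^\theta)$ at infinity. So $m(s)s^{-\theta}$ is nonincreasing. Combining this with the Schwarz lemma on the unbranched disc $|t-t_0|<1/2$ gives
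$$\varepsilon^\theta m(1)\le m(\varepsilon)\le|\phi(t_0)|+4\varepsilon\, m(1).$$
Choose $\varepsilon$ with $8\varepsilon<\varepsilon^\theta$, and use $|\phi(o)|\le m(1)$. ∎

The *monodromy group* of a marked cover is the stabilizer in $W$ of the connected component containing $o$.

**Lemma 2.3.** *Let $\lambda>0$ and $f=[Xt^\lambda]$. Then $f(o)$ is orthogonal to the fixed space of the monodromy group. Moreover, $f(o)=0$ if and only if $R(Xt^\lambda)=0$.*

*Proof.* The projection of $f$ to the fixed space is an entire function. By its behavior at $\infty$ it is a multiple of $t^\lambda$, so it vanishes at $0$.

If $R(Xt^\lambda)=0$, then $f=Xt^\lambda$ and $f(o)=0$. Conversely, suppose $f(o)=0$ and put $\eta=f'-\lambda f/t$. Each $\langle\eta,e_j\rangle$ is single-valued. It grows more slowly than $|t-v|^{-1}$ at each finite point $v$, and it tends to $0$ at $\infty$. So it vanishes. Thus $\eta=0$ and $f=Xt^\lambda$. ∎

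### The Hurwitz space

Put $\ell=\ell(w)$. Let $H^\circ$ be the space of minimal framed marked covers of type $w$ with $\ell$ distinct nonzero branch points $u_i$. It is a finite unramified cover of the configuration space of $\ell$ points in $\mathbb C^*$. Let $H=H_w$ be the normalization of $\operatorname{Sym}^\ell\mathbb C$ in $H^\circ$. Rescaling $t$ makes each connected component of $H$ a normal affine cone. Its unique point over the origin is its *vertex*. We need four properties of $H$.

**(H1) Points.** By normality, each $h\in H$ has small neighborhoods with connected intersection with $H^\circ$. On such a neighborhood the cover is constant outside small discs around the limiting branch points. So $h$ determines a minimal framed cover, which we mark by a limit of the nearby markings. Every minimal cover arises this way, as one sees by factoring its local monodromies into reflections.

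The nearby covers have a constant monodromy group $W_h$ over a small disc about $0$. Put $\mathfrak t_h=\mathfrak t^{W_h}$. By minimality, this is also the fixed space of the local monodromy of $h$ at $o$.

**(H2) Holomorphy.** The sections $[Xt^\lambda]$ vary holomorphically on $H^\circ$. They are locally bounded on $H$, by (1) and the maximum principle. By Montel's theorem and uniqueness, they converge at $h\in H$ to the corresponding section for $h$, away from the branch points.

Their values at $o$ also converge. Indeed, over a small disc the $\mathfrak t_h$-component is single-valued. The orthogonal component is bounded by its maximum on a tiny circle, where the limit is small.

By normality, $[Xt^\lambda](o)$ is therefore holomorphic on $H$, as are the values of $[Xt^\lambda]$ away from the branch points. In particular $E_h(o)$ is holomorphic in $h$. Its image is $\mathfrak t_h$, and its $j$th column is homogeneous of weight $\theta_j$ when $t$ has weight $1$.

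**(H3) Strata.** A *stratum* $S$ of codimension $j$ is an irreducible component of the locus where at least $j$ of the $u_i$ vanish. It has dimension $k=\ell-j$. Let $S^\circ$ be the open part where the other $k$ points are distinct and nonzero.

Let $h\in S^\circ$ have local monodromy $w'$ at $0$. Restriction to a small disc, together with the $k$ outer branch points, identifies a neighborhood of $h$ with an open subset of $H_{w'}\times\mathbb C^k$. This is clear on the open configuration space and extends by normality. Thus $S^\circ$ is smooth, and $\mathfrak t_S=\mathfrak t_h$ and $\Theta_S=\Theta(w')$ do not depend on $h$. Let $m_S$ be the local degree of $H\to\operatorname{Sym}^\ell\mathbb C$ at $h$.

A *sheet* of $S$ is a component of the part of $S^\circ$ lying over the contractible chamber $2\pi>\arg u_1>\dots>\arg u_k>0$. On a sheet, travel counterclockwise from the framing along a large circle, then radially inward to $u_i$. This identifies the monodromy at $u_i$ with a reflection $s_{\alpha_i}$.

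For $k=\ell$, sheets correspond to pairs consisting of a factorization $w=s_{\alpha_1}\cdots s_{\alpha_\ell}$ and a marking $x\in W$. Letting the last $j$ points tend to $0$ sends such a pair to a sheet of a stratum $S$ with
$$\mathfrak t_S=x\,\mathfrak t^{w'},\qquad\Theta_S=\Theta(w'),\qquad w'=s_{\alpha_{k+1}}\cdots s_{\alpha_\ell}.\tag{3}$$
Each sheet of $S$ comes from exactly $m_S$ pairs.

**(H4) Radii.** The function $R(Xt^\lambda)$ is continuous on $H$. To see this, note that a monomial continues across a small disc around a nonzero branch point exactly when it is fixed by the monodromy of that disc. By minimality, the fixed space is the same for all nearby covers. The same argument shows that, locally on $S^\circ$, this radius is the maximum of $|u_i|$ over a fixed, possibly empty, set of indices.

## 3. Two computations on the Hurwitz space

### A cycle identity

Fix a connected component $H'$ of $H_w$ and a subspace $\mathfrak z\subset\mathfrak t$. Define $\operatorname{ev}:H'\times\mathbb C^r\to\mathfrak t$ by $\operatorname{ev}(h,x)=E_h(o)x$. Call a stratum $S$ *admissible* if $\mathfrak t_S\supset\mathfrak z$.

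Over $S^\circ$, the set $\operatorname{ev}^{-1}(\mathfrak z)$ is a vector bundle of total dimension $\ell+\dim(\mathfrak z\cap\mathfrak t_S)$. Over the complement of all the $S^\circ$, its dimension is less than $\ell+\dim\mathfrak z$. Its components of dimension $\ell+\dim\mathfrak z$ are therefore the closures $N_S$ of these bundles for admissible $S$.

For admissible $S$, let $Z_S$ be the cycle of zeros of $\operatorname{ev}:S\times\mathbb C^r\to\mathfrak t_S/\mathfrak z$. The dimension count shows that this is a proper intersection.

**Proposition 3.1.** *With $j=\operatorname{codim}S$,*
$$[N_{H'}]=\sum_{S\subset H'\text{ admissible}}\frac{(-1)^j}{j!}\,m_S\Theta_S\,Z_S .$$

*Proof.* We use induction on $\ell$. The case $\ell=0$ is trivial.

Near a point of $S^\circ$, let $h'\in H_{w'}$ be the restricted cover from (H3). Over the small disc we have $E_h=E_{h'}B_h(t)$, with $B$ invertible and holomorphic in $(h,t)$. After replacing $x$ by $B_h(0)x$, the assertion becomes the one for $w'$, multiplied by $\mathbb C^k$. By induction, the two sides differ by $\kappa[N_{h_0}]$, where $h_0$ is the vertex. We may assume that $h_0$ is admissible.

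The coordinates $x_i$ with $\theta_i=0$ parametrize the $\mathfrak t_{h_0}$-component of $\operatorname{ev}$, and the other coordinates contribute only to its orthogonal complement. So we may split off the former and assume $\mathfrak z=0$. Then $N_{H'}=H'\times\{0\}$.

Give $t$ weight $1$ and $x_i$ weight $z-\theta_i$, for a positive integer $z$. Then $\operatorname{ev}$ has weight $z$. Take weighted degrees of cycles, normalized so that an affine space has degree the inverse of the product of its weights. Bézout's theorem gives
$$\frac{m_{h_0}}{\ell!}\prod_{\theta_i\ne0}(z-\theta_i)=\kappa+\sum_{S\subset H'}\frac{(-1)^j}{j!}\,m_S\Theta_S\deg(S)\,z^{\dim S}.\tag{4}$$
This is an identity of polynomials in $z$. At $z=0$, the term $S=\{h_0\}$ equals the left side and the other terms of the sum vanish. Hence $\kappa=0$. ∎

### A local degree

From now on $w$ is the monodromy of $\gamma$, so $\ell=r$. Fix an integer $N>\max(r,\max_\alpha\nu_\alpha)$. On $H$ define
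$$\Psi=\sum_{\lambda<N}[X_\lambda t^\lambda](o),\qquad R_\lambda=R(X_\lambda t^\lambda),\qquad\rho=\max_{\lambda<N}R_\lambda^\lambda.$$
On a sheet, $R_\lambda=\max\{|u_i|:\alpha_i(X_\lambda)\ne0\}$. So, near a vertex,
$$\rho=\max_i|u_i|^{\nu_{\alpha_i}}\quad\text{on each sheet}.\tag{5}$$
By continuity, $\rho\ge(\max_i|u_i|)^{\max\nu_\alpha}$ throughout a neighborhood of the vertex.

**Lemma 3.2.** *Near each vertex, $C^{-1}\rho\le|\Psi|\le C\rho$ for some constant $C$.*

*Proof.* It suffices to show that every sequence $h_n\in H^\circ$ tending to a vertex has a subsequence on which $\Psi/\rho$ has a finite nonzero limit. We pass to subsequences freely. Terms with $R_\lambda=0$ vanish and can be ignored.

Fix $\lambda$. We may assume that each $u_i/R_\lambda$ converges in $\mathbb P^1$. Restrict $h_n$ to a disc containing exactly those branch points for which the limit is finite, and rescale by $R_\lambda^{-1}$. Frame the resulting cover $h_n'$ arbitrarily. We may assume that:

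- its type $w'$ and its monodromy group $W_\lambda$ are constant;
- the continuation of $X_\lambda t^\lambda$ is a constant monomial $X't^\lambda$ in this framing;
- $h_n'\to h'$ in $H_{w'}$.

For fixed large $L$, apply $\mathcal C_{LR_\lambda}$, formed with $h_n$, to the two sections $X_\lambda t^\lambda$ and $R_\lambda^\lambda[X't^\lambda]_{h_n'}(t/R_\lambda)$. The second extends over the disc. By (1), (2) and Lemma 2.2, for large $n$,
$$\bigl|R_\lambda^{-\lambda}[X_\lambda t^\lambda]_{h_n}(o)-[X't^\lambda]_{h'_n}(o)\bigr|\le C'L^{-1/|W|},$$
with $C'$ independent of $n$ and $L$. By (H2),
$$R_\lambda^{-\lambda}[X_\lambda t^\lambda]_{h_n}(o)\longrightarrow v_\lambda:=[X't^\lambda]_{h'}(o).$$
By (H4), $R(X't^\lambda)=1$ at $h'$. Lemma 2.3 now gives $v_\lambda\ne0$ and $v_\lambda\perp\mathfrak t^{W_\lambda}$. If $R_\mu/R_\lambda\to0$, then $W_\mu\subset W_{h'}$ fixes $v_\lambda$, so $v_\mu\perp v_\lambda$.

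We may assume that $R_\lambda^\lambda/\rho\to c_\lambda\in[0,1]$ for each $\lambda$, with some $c_\lambda=1$. If $\mu<\lambda$ and $c_\mu c_\lambda\ne0$, then $R_\mu/R_\lambda\to0$, because $\rho\to0$. So $\Psi/\rho$ tends to $\sum c_\lambda v_\lambda$, a sum of orthogonal vectors that are not all zero. ∎

**Proposition 3.3.** *Let $S$ be a stratum of dimension $k$. Let $\psi:S\to\mathfrak t_S$ be holomorphic near the vertex, with $\psi=\Psi+O(\max|u_i|^N)$. Then $\psi$ is finite at the vertex, with local degree*
$$d_S=\frac1{k!}\sum_{\text{sheets of }S}\nu_{\alpha_1}\cdots\nu_{\alpha_k}.$$

*Proof.* Note that $\dim\mathfrak t_S=k$. We may assume $k>0$. By Lemma 3.2 and the choice of $N$, the functions $\varphi_1=\log|\psi|$ and $\varphi_2=\log\rho$ differ by a bounded amount. In particular, the vertex is an isolated zero of $\psi$.

Pull both functions back to a resolution of $S$ that is an isomorphism over $S^\circ$. They are plurisubharmonic. For $\varphi_2$, this follows from (H4) on $S^\circ$, and extends across the analytic complement by continuity.

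Define the mass of $\varphi_i$ to be $\int(dd^c\max(\varphi_i,\log\varepsilon))^k$ for small $\varepsilon$. We normalize $dd^c$ so that $\log|z|$ on $\mathbb C^k$ has mass $1$. By Stokes' theorem, the total Monge–Ampère mass of a bounded plurisubharmonic function is unchanged by a modification on a compact set. The mass of $\varphi_1$ is $d_S$.

The two masses agree, by Demailly's comparison argument [De]. For $\delta>0$ and large $C$, the function $\max(\varphi_1-C,(1+\delta)\varphi_2)$ equals its first entry near the polar set, and its second entry outside a compact set. So the mass of $\varphi_1$ is at most $(1+\delta)^k$ times that of $\varphi_2$. Let $\delta\to0$ and exchange the roles.

It remains to compute the mass of $\varphi_2$. Its Monge–Ampère measure does not charge proper analytic subsets [BT], so we may work on $S^\circ$. There $\varphi_2$ is locally $\max_{i\in D}\lambda_i\log|u_i|$, for some index set $D$ and some $\lambda_i>0$. The measure vanishes unless $D=\{1,\dots,k\}$. In that case it is $\prod\lambda_i$ times the Haar probability measure of the torus $|u_i|^{\lambda_i}=\varepsilon$. It therefore does not charge the walls between chambers. By (5), each sheet contributes $\prod_i\nu_{\alpha_i}/k!$. ∎

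## 4. Deformation in a Hitchin fibration

### Setup

Let $\operatorname{ch}:\mathfrak g\to\mathfrak c=\mathfrak t/W\cong\mathbb C^r$ be the Chevalley map. Let $\mathfrak t_w=\bigoplus_jO\,\xi_jt^{\theta_j}$. It is the set of bounded elements in the centralizer of $\gamma$ in $\mathfrak g(F)$. All its elements are topologically nilpotent, since every $\theta_j$ is positive. Put $\Lambda=d\operatorname{ch}_\gamma(\mathfrak t_w)$, a lattice in $\mathfrak c(O)$.

We may replace $\gamma$ by any sufficiently close element $\gamma'$ of its centralizer. Indeed, the gradients of the invariant polynomials at $\gamma$ and at $\gamma'$ span the same lattice, and $\gamma'-\gamma$ lies in $t$ times that lattice. The lattice is contained in every conjugate of $\mathfrak g(O)$ that contains either element. So the two elements have the same fibers $\mathrm{Fl}_I$ and $\mathrm{Fl}_I^+$. Thus only a finite jet of $\operatorname{ch}(\gamma)$ matters.

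Consider Higgs bundles on $\mathbb P^1$ twisted by a large even multiple of $\infty$, with Hitchin base $A$. We take the twist large enough that $A\to\mathfrak c(O)/t^N\Lambda$ is onto, and choose a subspace $A'\subset A$ with
$$\mathfrak c(O)=A'\oplus t^N\Lambda.\tag{6}$$

Choose a general $a\in A$ with the required jet. Such sections have arbitrary first jets at any one nonzero point, and arbitrary values at any two. By Bertini's argument, the discriminant of $a$ has only simple zeros away from $0$, and its cameral curve is irreducible. We may assume $a=\operatorname{ch}(\gamma)$. After rescaling $t$, the closed unit disc $\Delta$ contains no zero of the discriminant other than $0$.

For $b$ in a small ball $U$ about $a$, there is a unique lift $\gamma_b$ of $b$ to $\mathfrak t$ along $|t|=1$ that is close to $\gamma(t)$. It frames the normalized cameral cover over $\Delta$, and extends to a section of that cover. We call $b$ *minimal* if this cover, extended without branching outside $\Delta$, is minimal. Let $W_b$ be its monodromy group.

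Fix $I$ and put $\mathfrak z=\mathfrak t^{W_I}$. Let $M$ be the coarse moduli space of Higgs bundles $(\mathcal F,\phi)$ over $U$, with a parabolic reduction of type $I$ at $0$ for which $\phi(0)\in y+\mathfrak n_I$ with $y\in\mathfrak z$. Write $M_{b,y}$ for the fibers of the map $\sigma:M\to U\times\mathfrak z$.

We use the following standard facts, in their form over $\mathbb C$. See [N, §§2.4, 3.8, 4.11, 4.15, 6.1], and [Y, §2] for parabolic structures.

1. Over the anisotropic locus, which contains $U$, the Hitchin stack is Deligne–Mumford and proper. Since our cameral curves are irreducible, the automorphism groups lie in $T^W=Z(G)$, and so equal $Z(G)$. Hence $\sigma$ is proper, and $M$ is smooth wherever its stack is smooth.

2. Since $G$ is simply connected, the regular centralizer $J_b$ is the sheaf of equivariant maps from the cameral curve to $T$. Define $J_b^\flat$ in the same way using the normalization. Then $J_b^\flat(O_v)$ is the maximal bounded subgroup of $J_b(F_v)$. The algebraic group $P_b=H^1(\mathbb P^1,J_b)$ acts on $M_{b,y}$.

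3. (*Product formula.*) Let $\Sigma$ consist of $0$ and the multiple zeros of the discriminant. For $v\in\Sigma$, let $M_v$ be the local affine Springer fiber, defined by the condition $y+\mathfrak p_I^+$ at $0$ and by $\mathfrak g(O_v)$ elsewhere. Then $P_b\times\prod_\Sigma M_v\to M_{b,y}$ is onto, and its fibers are the orbits of $\prod_\Sigma J_b(F_v)$. Outside $\Sigma$, the Higgs field is regular.

Put $P_b^\flat=H^1(\mathbb P^1,J_b^\flat)$. The map $P_b\to P_b^\flat$ is onto, with kernel $L_b=\prod_\Sigma J_b^\flat(O_v)/J_b(O_v)$. Local stabilizers are bounded. So by (3), the stabilizer in $P_b$ of a point of $M_{b,y}$ is the stabilizer in $L_b$ of a corresponding point of $\prod M_v$.

### Removing the abelian part

Let $T_c$ be the maximal compact subgroup of $T$. Let $\mathcal T_b\subset J_b^\flat$ be the sheaf of locally constant equivariant maps to $T_c$. The quotient is the sheaf of equivariant harmonic maps to $\mathfrak t_{\mathbb R}$.

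On a connected compact curve, the sheaf of harmonic functions has cohomology $\mathbb R$ in degrees $0$ and $1$, with trivial action of automorphisms, and no higher cohomology. Since $\mathfrak t^W=0$, the quotient is acyclic. Thus $P_b^\flat=H^1(\mathbb P^1,\mathcal T_b)$.

Outside $\Delta$ the cameral curves are smooth and form a topologically trivial family. So the compact abelian Lie group
$$K=H^1_c(\mathbb P^1\setminus\Delta,\mathcal T_b)$$
is independent of $b$, and it maps to $P_b$. Regluing by locally constant cocycles gives a real-analytic action of $K$ on $M$ that preserves $\sigma$.

The group $H^2_c(\mathbb P^1\setminus\Delta,\mathcal T_b)$ is the group of coinvariants $(T_c)_W$, which is trivial. We obtain an exact sequence
$$0\to T^{W_b}/Z(G)\to K\to P_b^\flat\to H^1(\Delta,\mathcal T_b)\to0.\tag{7}$$
The first term, which we call $K_b$, is finite. The last term is the cokernel of $T_c\to\prod_{v\in\Delta}T_c/T_c^{w_v}$, a torus of dimension $\sum\ell(w_v)-r$. It is trivial exactly when $b$ is minimal. All stabilizers of $K$ on $M_{b,y}$ lie in $K_b$.

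For a compact $K$-stable subanalytic set $Y\subset M$, put
$$e(Y)=\int_{Y/K}\frac{d\chi}{|\mathrm{Stab}|}.$$
This is Euler integration of a constructible function on the subanalytic orbit space. It is invariant under equivariant homeomorphisms and satisfies Fubini's theorem. Put $e(b,y)=e(M_{b,y})$.

**Lemma 4.1.**

(a) *$e(a,0)=\chi(\mathrm{Fl}^+_{I,\gamma})/|K_a|$.*

(b) *If $b$ is not minimal, then $e(b,y)=0$.*

(c) *Suppose $b$ is minimal, its cover is unbranched at $0$, and every branch point is a simple zero of the discriminant. If $\operatorname{ch}(y)=b(0)$ and $y$ has stabilizer $W_I$, then $e(b,y)=1/|K_b|$.*

(d) *Suppose $y$ has stabilizer $W_I$ and $M_{b,y}\ne\emptyset$. Then every branch of $\gamma_b$ with value $y$ at $0$ is $y+O(t)$.*

*Proof.* (a) Here $\Sigma=\{0\}$, and $J_a(F)=J_a^\flat(O)$ by ellipticity. The product formula and (7) give $M_{a,0}\cong K\times^{K_a}\mathrm{Fl}^+_{I,\gamma}$.

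(b) Since $L_b$ has finitely many components, the maximal compact subgroup of $P_b$ maps onto $P_b^\flat$. Choose a circle in it with nontrivial image in the last term of (7). This circle acts on $M_{b,y}/K$ without fixed points and preserves the integrand. So the integral vanishes.

(c) The cover is unbranched at every $v\in\Sigma$, so $J_b(F_v)=T(F_v)$. The fixed set of the constant torus $T$ on $M_v$ is the single orbit $T(F_v)/T(O_v)$. At $v=0$ this uses the hypothesis on the stabilizer of $y$. Hence the fixed set of $\prod_\Sigma T_c$ on $M_{b,y}$ is $P_b^\flat=K/K_b$.

There are no further fixed points in $M_{b,y}/K$. Indeed, an orbit of $\prod T_c$ that lies in a $K$-orbit lies in a $K_b$-orbit, and so is a point. Torus localization gives the claim.

(d) The operator $\operatorname{ad}y$ is invertible on $\mathfrak g/\mathfrak l_I$. So any element of $y+\mathfrak p_I^+$ is $G(O)$-conjugate to an element of $y+t\,\mathfrak l_I(O)$. ∎

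### A conservation law

**Lemma 4.2.** *The space $M$ is smooth along $M_{a,0}$. There the image of $d\sigma$ contains $(A\cap\Lambda)\oplus\mathfrak z$.*

*Proof.* Trivialize near $0$, so that $\phi\in\mathfrak p_I^+$ is conjugate to $\gamma$. Identify $\mathfrak t_w$ with the bounded part of its centralizer. We claim that
$$\zeta-\eta\in\mathfrak p_I^++[\mathfrak g(F),\phi]\qquad\text{for all }\zeta\in\mathfrak t_w,\ \eta\in\mathfrak z.\tag{8}$$
Pair $\mathfrak g(F)$ with itself by the constant term of the Killing form. The right side of (8) is an open subspace. Its annihilator consists of those $\xi\in\mathfrak p_I$ that commute with $\phi$, and any such $\xi$ lies in $\mathfrak t_w$. Hence $\langle\zeta,\xi\rangle\in tO$. Also, the image of $\xi$ in $\mathfrak l_I$ is nilpotent, so it is orthogonal to the central element $\eta$. This proves (8).

Deformations are governed by the two-term complex given by $\operatorname{ad}\phi$. Its completed stalk at $0$ is $\mathfrak p_I\to\mathfrak z+\mathfrak p_I^+$. Let $\mathcal Q$ be its cokernel sheaf, and let $\mathcal A$ be the vector bundle with $A=H^0(\mathcal A)$.

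The map $d\operatorname{ch}_\phi$ and the projection to $\mathfrak z$ define a map $\mathcal Q\to\mathcal A\oplus\mathfrak z$, where $\mathfrak z$ is a skyscraper sheaf at $0$. This map has torsion kernel. Its image $\mathcal L$ equals $\mathcal A$ away from $0$, where $\phi$ is regular. By (8), the completed stalk of $\mathcal L$ at $0$ contains $\Lambda\oplus\mathfrak z$.

The obstruction space is $H^1(\mathcal Q)=H^1(\mathcal L)$, which vanishes because the twist is large. The tangent space surjects onto $H^0(\mathcal Q)$, and hence onto $H^0(\mathcal L)\supset(A\cap\Lambda)\oplus\mathfrak z$. ∎

Put $V=\mathfrak t_w/t^N\mathfrak t_w$. Let $c(b)\in V$ collect the Fourier coefficients of $\gamma_b-\gamma$ on $|t|=1$ whose exponents lie in $(0,N)$. Define the holomorphic map
$$q:U\times\mathfrak z\to(A/A')\times V\times\mathfrak z,\qquad q(b,y)=(b-a,\ c(b),\ y).$$
By (6), its differential at $(a,0)$ is bijective on $(A\cap\Lambda)\oplus\mathfrak z$. So $q\sigma$ is a submersion near $M_{a,0}$.

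**Proposition 4.3.** *For a small closed ball $B$ about $(a,0)$ and all sufficiently small $p$,*
$$e(a,0)=\int_{B\cap q^{-1}(p)}e(b,y)\,d\chi.$$

*Proof.* For $p=0$ this follows from the local conic structure of subanalytic sets.

The squared distance from $(a,0)$ pulls back to a proper real-analytic function on the manifold $(q\sigma)^{-1}(0)$. So it has no small positive critical values. Ehresmann's theorem for manifolds with boundary, applied with a $K$-invariant metric, shows that the spaces $\sigma^{-1}(B\cap q^{-1}(p))$ are equivariantly diffeomorphic for small $p$. They therefore have the same value of $e$. ∎

## 5. Proof of the Theorem

**Step 1: parametrizing the minimal $b$.** Let $\mathcal B$ be the Banach space of continuous maps $\Delta\to\mathbb C^r$ that are holomorphic in the interior. For $h$ near a vertex $h_0$, the sections over $\Delta$ are $E_hg$ with $g\in\mathcal B$. Write $\gamma=E_{h_0}g_0$, and consider the equations
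$$\operatorname{ch}(E_hg)\in a+A',\qquad(\text{Fourier coefficients of }E_hg-\gamma\text{ with exponents in }(0,N))=c.$$

At $(h_0,g_0)$ their derivative in $g$ is
$$\mathcal B\to(\mathcal B/A')\oplus V,\qquad \xi\mapsto(d\operatorname{ch}_\gamma E_{h_0}\xi,\ E_{h_0}\xi\bmod t^N).$$
The matrix $d\operatorname{ch}_\gamma E_{h_0}$ is invertible on $\Delta\setminus\{0\}$, so this derivative is an isomorphism by (6). The implicit function theorem gives a unique nearby solution $g(h,c)$, holomorphic in $(h,c)$. Put
$$b(h,c)=\operatorname{ch}(E_hg(h,c)),\qquad y(h,c)=E_h(o)\,g(h,c)(0).$$

By (H1) and uniqueness, every pair $(b,y)$ near $(a,0)$, with $b\in a+A'$ minimal and $\operatorname{ch}(y)=b(0)$, has this form.

Since $N>r$, the map
$$c\mapsto g(h,c)\bmod t\prod_i(t-u_i)\tag{9}$$
is a submersion at $(h_0,0)$, and hence nearby.

Now take $c=0$ and put $R=\max|u_i|$. On the annulus $R<|t|<1$, the section $E_hg$ is the sum of $\sum_{\lambda<N}X_\lambda t^\lambda$, terms with negative exponents, and a tail that is uniformly $O(|t|^N)$ for $|t|\le1/2$. Applying $\mathcal C_{2R}$ and Lemma 2.2 gives
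$$y(h,0)=\Psi(h)+O(R^N).$$
By Proposition 3.3, the map $(h,c)\mapsto(c,y(h,c))$ is finite near $(h_0,0)$. Its restriction $S\times V\to V\times\mathfrak t_S$ has local degree $d_S$.

**Step 2: the points that contribute.** Apply Proposition 4.3 with $p=(0,c,y)$, where $(c,y)\in V\times\mathfrak z$ is small and general. Then $y$ has stabilizer $W_I$. By Lemma 4.1(b) and Step 1, only the finitely many solutions $h$ of $y(h,c)=y$ can contribute. These solutions tend to the vertices as $p\to0$, so they all give points of $B$.

The locus $\{y(h,c)\in\mathfrak z\}$ is the pullback of $\operatorname{ev}^{-1}(\mathfrak z)$ under $(h,c)\mapsto(h,g(h,c)(0))$. This map is smooth by (9). So the locus has dimension $\dim V+\dim\mathfrak z$, and our solutions are general points of the pullbacks of the $N_S$.

Suppose $S$ has positive codimension. Then a general section with value in $\mathfrak z$ at $o$ has a nonzero term at $0$ with exponent in $(0,1)$. By Lemma 4.1(d), such solutions contribute nothing.

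Suppose instead that $h\in H^\circ$. By (9), the values $g(u_i)$ are general. So the discriminant has simple zeros at the $u_i$, and Lemma 4.1(c) applies. Each such pair $(b,y)$ comes from exactly $|W_I|$ solutions, which differ in their marking. Using Lemma 4.1(a), we get
$$\chi(\mathrm{Fl}^+_{I,\gamma})=\frac1{|W_I|}\sum_{h\in H^\circ,\ y(h,c)=y}\frac{|T^w|}{|T^{W_{b(h,c)}}|}.\tag{10}$$

The summand is constant on each component of $H$. To evaluate it on the sheet of $\underline\alpha$, write
$$(1-w)v=\sum_i\alpha_i(v)\,s_{\alpha_1}\cdots s_{\alpha_{i-1}}\alpha_i^\vee.$$
The coroots in this sum span $\sum\mathbb Z\alpha_i^\vee$. Hence
$$|T^w|=\det(1-w)=\Bigl[X^*(T):\sum\mathbb Z\alpha_i\Bigr]\operatorname{ind}(\underline\alpha).$$
Since $G$ is simply connected, $T^{s_\alpha}=\ker\alpha$. So the first factor is $|T^{W_b}|$, and the summand in (10) is $\operatorname{ind}(\underline\alpha)$. Write $\operatorname{ind}(S)$ for its value on the component containing $S$.

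**Step 3: counting.** The number of solutions in $H'\cap H^\circ$ is the degree over $V\times\mathfrak z$ of the pullback of $N_{H'}$. By Step 1 and conservation of number, the pullback of $Z_S$ has degree $d_S$. So Proposition 3.1 turns (10) into
$$\chi(\mathrm{Fl}^+_{I,\gamma})=\frac1{|W_I|}\sum_{S\text{ admissible}}\operatorname{ind}(S)\,\frac{(-1)^j}{j!}\,m_S\Theta_S\,d_S,\qquad j=\operatorname{codim}S.$$

Insert the value of $d_S$ from Proposition 3.3. By (H3), summing over sheets with the weights $m_S$ is the same as summing over pairs $(\underline\alpha,x)\in\mathrm{Red}(w)\times W$. By (3), admissibility means $xw'x^{-1}\in W_I$, which holds for $|W_I|\pi_I(w')$ values of $x$. This is the asserted formula for $\mathrm{Fl}^+_{I,\gamma}$.

**Step 4: from $\mathrm{Fl}^+$ to $\mathrm{Fl}$.** Let $x\in\mathfrak g$ be nilpotent. Consider the variety of parabolic subalgebras of type $I$ containing $x$, and the variety of those containing $x$ in their nilradical. By [BM], their Euler characteristics are the multiplicities of the trivial and sign characters of $W_I$, respectively, in the cohomology of the Springer fiber of $x$.

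Solomon's identity states that
$$\pi_I=\sum_{I'\subset I}(-1)^{|I'|}\operatorname{sgn}\cdot\pi_{I'}.$$
Applying it in each fiber over $\mathrm{Gr}_\gamma$ and integrating gives
$$\chi(\mathrm{Fl}_{I,\gamma})=\sum_{I'\subset I}(-1)^{|I'|}\chi(\mathrm{Fl}^+_{I',\gamma}).$$
Since $\operatorname{sgn}(s_{\alpha_{k+1}}\cdots s_{\alpha_r})=(-1)^{r-k}$, the same identity converts the formula of Step 3 into the formula for $\mathrm{Fl}_{I,\gamma}$. For $I=\emptyset$, only the term $k=r$ survives. ∎

## 6. The corollaries and examples

*Proof of Corollary 1.* The first formula is immediate. For the second, $\deg(S)$ is the number of sheets of $S$ divided by $k!$. Multiply (4), with $\kappa=0$, by $\operatorname{ind}(H')/|W|$ and sum over the components $H'$. By (H3) this gives
$$n(w)\prod_j(z-\theta_j)=\frac1{r!}\sum_{\underline\alpha}\operatorname{ind}(\underline\alpha)\sum_k\binom rk(-1)^{r-k}z^k\,\Theta(s_{\alpha_{k+1}}\cdots s_{\alpha_r}).$$
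Set $z=-\nu$ and compare with the Theorem for $\pi_I=1$. ∎

*Proof of Corollary 2.* All root valuations equal $s/2d$. The element $w$ is a product of $p$ negative $d$-cycles. The $\theta_j$ are the numbers $(2i-1)/2d$ for $1\le i\le d$, each repeated $p$ times.

A reduced factorization defines a graph on $\{1,\dots,n\}$, with short roots as edges and long roots as loops. The roots form a basis, so each connected component has as many edges as vertices. There are two kinds of component.

- *A tree with one loop.* This factors a single negative cycle, which is a Coxeter element of type $C_d$. There are $d^d$ such factorizations, each of coroot index $1$.

- *A component without loops.* By Riemann–Hurwitz, the underlying permutation has exactly two cycles. Hurwitz's formula [GJ] gives $(2d-1)!\,d^{2d}/((d-1)!)^2$ transitive factorizations of a permutation of type $(d,d)$ into $2d$ transpositions. Each has two signed lifts with the required product, because the $2^{2d}$ choices of signs map affinely onto the $2^{2d-1}$ even sign vectors. The coroot index is $2$.

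Weight these counts by the index and divide by the factorial of the number of factors. They become $d^d/d!$ and $2d\,(d^d/d!)^2$. There are $p!/(2^kk!(p-2k)!)$ ways to choose $k$ disjoint pairs of cycles. Shuffling the factorizations of the components gives
$$n(w)=(d^d/d!)^p\,a_p(d).$$
Now apply Corollary 1. ∎

**Examples.**

1. For a Coxeter element, $n(w)=h^r/|W|$, where $h$ is the Coxeter number. At slope $s/h$, Corollary 1 gives $s^r$ and $\prod_j(s+m_j)/|W|$, where the $m_j$ are the exponents. These are the known formulas of [LS, Fa, Sa, So].

2. In $\mathfrak{sl}_4$, let $\gamma$ have eigenvalue $t^{3/2}+t^{7/4}$, so that it is not homogeneous. The Theorem gives $\chi(\mathrm{Fl}_\gamma)=243$ and
$$\chi(\mathrm{Gr}_\gamma)=\tfrac{81}8+\tfrac{39}4+\tfrac{23}8+\tfrac14=23.$$
The latter agrees with Piontkowski's value for the semigroup $\langle4,6,13\rangle$ [P].

3. In $\mathfrak{sp}_6$ at slope $1/2$, Corollary 2 gives $\chi(\mathrm{Fl}_\gamma)=42$ and $\chi(\mathrm{Gr}_\gamma)=7$.

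4. In type $E_8$ at slope $s/2$ with $s$ odd, we have $w=-1$. There are $2025$ sets of eight orthogonal positive roots, each of index $16$. So $\chi(\mathrm{Gr}_\gamma)=32400\,((s+1)/2)^8$.
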